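\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\stmt}[2]{\par\medskip\noindent{\bf #1.} {\sl #2}\par\medskip}
\newcommand{\tG}{\tilde G}
\newcommand{\tM}{\tilde M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cO}{\mathcal O}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Twisted endoscopic transfer, infinitesimal characters and depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
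\maketitle

\noindent{\bf Introduction}
\medskip

Let $F$ be a finite extension of $\mathbb Q_p$. In [W], Waldspurger sets up the transfer of orbital integrals from a twisted space $\tG$ over $F$ to its endoscopic spaces, and describes its image ([W], Theorem 2.4 and Proposition 4.11). Neither statement relates the level of a function to the level of its transfer. We do so here. Write $E_r$ for the Bernstein projector onto the representations of depth at most $r$, and $E'_r$ for its analogue on the endoscopic side. The identity one would like is
$$(*)\qquad \tr(E_rf)=E'_r\tr(f)\qquad\text{for all }r\geq0.$$
We prove it for ordinary and twisted endoscopy in the tame situation. This covers every elliptic datum as soon as $p$ is odd, $p>\mathrm{rank}(G)+1$ and the twisting character is tame. The ramification of $F$ over $\mathbb Q_p$ is arbitrary. We show that $(*)$ is false in general, and we prove a substitute which holds {\it for every $p$ and every elliptic datum}. To each irreducible representation we attach an infinitesimal character, defined up to a bounded error, and we show that the transfer commutes with the corresponding central idempotents. This is a $p$-adic counterpart of Corollary 2.8 of [W], which concerns the real field. It implies that the transfer changes depth by a bounded amount.

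The closest earlier result is Waldspurger's theorem [W2], which treats $r=0$, ordinary endoscopy and large $p$. For classical groups and large $p$, depths in Arthur's $L$-packets were studied by Ganapathy and Varma [GV] and by Oi [O]. Bezrukavnikov, Kazhdan and Varshavsky proved that $E_r$ is a stable distribution for very good $p$ [BKV]. In the tame case our idempotents are finer than the $E_r$: in positive depth they separate the parameters of Chen, DeBacker and Tsai [CDT], see also [BC]. Bhattacharya and Li recently proved their stability for split groups, with restrictions on $p$ [BL]. Hansen proved that the Fargues--Scholze centre preserves unstable functions [Hn]. These last three stability theorems do not address the transfer to a proper endoscopic group. Our results are instances of what Haines's conjecture on the stable centre predicts [Ha]. We do not prove that conjecture, we do not make the bounded error explicit, and we say nothing about function fields.

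Section 1 contains the definitions and the theorem. Section 2 reduces the theorem to a local assertion: near a semisimple point, our idempotents are Fourier multipliers. The strategy of descending to Lie algebras and using the Fourier transform is that of [W] 4.12 and [W2]. Section 3 treats arbitrary $p$. It rests on a uniform version of the argument by which Howe and Harish-Chandra proved Howe's conjecture for Lie algebras ([Ho], [HC]), and on lattices of the kind used by Howe and Yu [Y] to construct representations. Section 4 treats the tame case. There we move points in the building in the manner of Moy--Prasad and DeBacker [DB], and replace the logarithm by a quasi-logarithm in the spirit of [KV]. Section 5 refines the description of the image and gives the counterexamples.

\section{Definitions and statement}

\subsection{Notation}
We use the definitions of sections 1 and 2 of [W] and fix Haar measures. Let $v$ be the valuation of $\bar F$ with $v(F^\times)=\mathbb Z$, $\mathfrak o$ the ring of integers of $F$, $\varpi$ a uniformizer, and $P_F\subset W_F$ the wild inertia group. Fix a character $\psi$ of $F$ trivial on $\varpi\mathfrak o$ but not on $\mathfrak o$. Gothic letters denote $F$-points of Lie algebras. For a lattice $L\subset\fg$, put $L^\perp=\{\zeta\in\fg^*;\la\zeta,L\ra\subset\varpi\mathfrak o\}$. The Fourier transform is $\hat\varphi(\zeta)=\int\varphi(X)\psi(\la\zeta,X\ra)dX$.

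Let $(G,\tG,\mathbf a)$ be as in [W] 1.5, and let $\omega$ be the character of $G(F)$ defined by $\mathbf a$. Let $\mathbf T$ be the canonical maximal torus of $G$, with its Galois action, its automorphism $\theta$ and its Weyl group $W$. We write $I(\tG)$ for the quotient of $C_c^\infty(\tG(F))$ by the functions whose regular $\omega$-twisted orbital integrals vanish. For an invariant open set $V$, $I(V)$ is the image of $C_c^\infty(V)$. Similar notation is used for Lie algebras, and $SI$ denotes the stable quotients.

Fix an elliptic relevant endoscopic datum $\mathbf G'=(G',\mathcal G',\tilde s)$ and auxiliary data $G'_1,\tG'_1,C_1,\hat\xi_1,\Delta_1$. They define a character $\lambda_1$ of $C_1(F)$ and the transfer
$$\tr:I(\tG)\to SI_{\lambda_1}(\tG'_1).$$
The homomorphism $\mathbf T\to\mathbf T'=\mathbf T/(1-\theta)\mathbf T$ is denoted by $\xi$, as are its realizations on the tori of a diagram ([W] 1.10).

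\subsection{The Bernstein centre}
We use the basic theory of twisted characters $\Theta_{\tilde\pi}$ of $\omega$-representations $\tilde\pi$, whose underlying representation of $G(F)$ is denoted by $\pi$. These characters are locally integrable [Cl]. They satisfy the formulas of van Dijk and Casselman for parabolic induction and Jacquet modules [L]. An element of $I(\tG)$ killed by all $\Theta_{\tilde\pi}$ with $\pi$ irreducible is zero [HL].

Let $e$ be an idempotent of the Bernstein centre of $G(F)$. It acts on $C_c^\infty(\tG(F))$ by left convolution, and $\Theta_{\tilde\pi}(ef)=e(\pi)\Theta_{\tilde\pi}(f)$. So it acts on $I(\tG)$. For a Levi space $\tM$, let $e_M$ act on an irreducible $\sigma$ by the scalar by which $e$ acts on the induced representation. Constant terms then satisfy
$$(1)\qquad (ef)_{\tM,\omega}=e_Mf_{\tM,\omega}.$$
Let $G(F)^1$ be the common kernel of the unramified characters. Since $e(\pi)$ is unchanged by unramified twists, the distribution $e$ is supported in $G(F)^1$. Hence

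(2) $e$ commutes with restriction to any union of cosets $G(F)^1\gamma$.

\noindent A function in $C^\infty_{c,\lambda_1}(\tG'_1(F))$ has compact support on each coset of $G'_1(F)^1$. By (2), what we prove for compactly supported functions on $\tG'_1(F)$ applies to it.

\subsection{Cells}
Put $\fa=X^*(\mathbf T)\otimes\bar F$. For $a\in\fa$, let $v(a)$ be the minimum of the $v(\la a,y\ra)$ for $y\in X_*(\mathbf T)$. Let $\ch:\fg^*\to\fa/W$ be the Chevalley map. Thus, if $\zeta$ vanishes on the nilradical of a Borel subalgebra over $\bar F$, $\ch(\zeta)$ is the orbit of its restriction to the torus. We consider two equivalence relations on $\fa$:
\begin{itemize}
\item[(A)] for a fixed real $R\geq0$: $a\sim b$ if $v(a-b)\geq-R$;
\item[(B)] $a\sim b$ if $v(a-b)\geq0$ or $v(a-b)>v(a)$.
\end{itemize}
A {\it cell} (an $R$-cell in case (A)) is the union of the $W$-translates of a class. A union of cells $\Omega$ is called {\it saturated}. The set $\ch^{-1}(\Omega)$ is then open and closed.

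To every irreducible representation $\pi$ of $G(F)$ we attach a cell $\Omega(\pi)$. This is done in 3.4 for (A) with $R$ large, and in 4.1 for (B) in the tame situation. The cell depends only on the restrictions of $\pi$ to compact subgroups, and

(1) if $\pi$ is a subquotient of the representation induced from an irreducible representation $\sigma$ of a Levi subgroup, then $\Omega(\sigma)\subset\Omega(\pi)$.

\noindent So $\Omega(\pi)$ is constant on Bernstein components. For saturated $\Omega$, let $e_\Omega$ be the central idempotent with $e_\Omega(\pi)=1$ exactly when $\Omega(\pi)\subset\Omega$. By (1), $(e_\Omega)_M$ is the idempotent $e_\Omega$ of $M$.

Let $\fa'$ and $\fa'_1$ be the analogues of $\fa$ for $G'$ and $G'_1$. The natural inclusions $\fa'\subset\fa$ and $\fa'\subset\fa'_1$ preserve $v$. For saturated $\Omega\subset\fa$, put
$$\Omega'=\{a\in\fa'_1;\ a\sim b\text{ for some }b\in\Omega\cap\fa'\}.$$
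This set is saturated, and $\Omega'\cap\fa'=\Omega\cap\fa'$.

\subsection{The tame situation}
Let $\mathbf W$ be the finite group of automorphisms of $X^*(\mathbf T)$ generated by $W$, $\theta$ and $\Gamma_F$. We call $(G,\tG,\mathbf a)$ {\it tame} if $p$ is odd, $p$ does not divide $|\mathbf W|$, and $\mathbf a$ is trivial on $P_F$. We say that {\it the situation is tame} if moreover $(G'_1,\tG'_1,1)$ is tame, $P_F\subset\mathcal G'$, and $\hat\xi_1$ is the identity on $P_F$. These conditions pass to Levi spaces.

\medskip\noindent{\bf Remarks.} (1) A lattice with an automorphism of order $p$ has rank at least $p-1$. So $p\nmid|\mathbf W|$ if $p>\dim\mathbf T+1$.

(2) If $(G,\tG,\mathbf a)$ is tame, every datum has auxiliary data making the situation tame. Indeed, $\mathcal G'$ defines a homomorphism from $P_F$ to $\pi_0(Z_{\hat G}(\tilde s))$. This group has order prime to $p$, so $P_F\subset\mathcal G'$. Take for $G'_1$ a $z$-extension split by the splitting field of $G'$. On $P_F$, an embedding $\hat\xi_1$ is given by a $W_F$-equivariant homomorphism into the torus $Z(\hat G'_1)$. We have $H^2(W_F/P_F,Z(\hat G'_1))=0$, because the $H^2$ of tame inertia vanishes and Frobenius minus one is onto on its $H^1$. So the homomorphism extends to a cocycle of $W_F$, by which we divide $\hat\xi_1$.

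\subsection{The theorem}
\stmt{Theorem}{Assume one of the following:

(A) $p$ and the data are arbitrary, and we use relation (A) with $R\geq R_0$, where $R_0$ depends only on the data of 1.1;

(B) the situation is tame, and we use relation (B).

\noindent Let $\Omega\subset\fa$ be saturated.

(i) If $(G,\tG,\mathbf a)$ is quasi-split with inner torsion, $e_\Omega$ descends to $SI(\tG)$. This assertion involves only $(G,\tG)$, and applies in particular to $\tG'_1$.

(ii) For every $f\in I(\tG)$, we have $\tr(e_\Omega f)=e_{\Omega'}\tr(f)$.}

\stmt{Corollary}{(i) In the tame situation, $E'_r$ descends to $SI_{\lambda_1}(\tG'_1)$ and $(*)$ holds for all $r\geq0$.

(ii) In general, there is a constant $c$ with the following properties, for all $r\geq0$ and all $f$. If $E_rf=f$, then $f$ has a transfer $f'$ with $E'_{r+c}f'=f'$. If $E_{r+c}f=0$, then $f$ has a transfer $f'$ with $E'_rf'=0$.}

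The theorem is proved in sections 2 to 4, and the corollary in 5.1.

\section{Reduction to Lie algebras}

\subsection{Compact elements}
Call $\gamma\in\tG(F)$ {\it compact} if the eigenvalues of $\ad_\gamma$ on $\fg$ are units. These elements form an invariant open and closed set $\tG_c$, which contains the elliptic elements. In the untwisted case, the next lemma is due to Dat [D].

\stmt{Lemma}{Every central idempotent $e$ preserves $I(\tG_c)$ and $I(\tG(F)-\tG_c)$.}

Proof. For a standard parabolic space $\tilde P=\tM N$, let $\tM^+$ be the set of $\gamma\in\tM_c$ whose eigenvalues on $\fn$ have absolute value $<1$. For $\gamma\in\tM_c$, the eigenvalues on a weight space of $A_{\tM}$ all have the same absolute value, which is read off from the determinant. So $\tM^+$ is the intersection of $\tM_c$ with an invariant union of cosets of $M(F)^1$.

Let $V_P$ be the set of conjugates of $\tM^+$. Considering the parabolic contracted by an element, we see that $\tG(F)$ is the disjoint union of the $V_P$, and that $G(F)\times^{M(F)}\tM^+\to V_P$ is bijective and \'etale. Hence $f\mapsto h=\mathbf 1_{\tM^+}f_{\tM,\omega}$ is an isomorphism $I(V_P)\to I(\tM^+)$. By Casselman's formula, $\Theta_{\tilde\pi}(f)=\Theta_{\tilde\pi_N}(h)$, where $\tilde\pi_N$ is the normalized Jacquet module.

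Let $f\in I(\tG_c)$ and $P\neq G$. The orbital integrals of $f_{\tM,\omega}$ are supported where $|\det(\ad_\gamma|\fn)|=1$. By 1.2(1) and (2), so are those of $(ef)_{\tM,\omega}$. They therefore vanish on $\tM^+$. Thus $e$ preserves $I(\tG_c)$.

Applying this to $\tM$ and using 1.2(2), we see that $e_M$ preserves $I(\tM^+)$. For $f\in I(V_P)$, let $f'\in I(V_P)$ correspond to $e_Mh$. Then $\Theta_{\tilde\pi}(f')=e(\pi)\Theta_{\tilde\pi}(f)$ for irreducible $\pi$. So $ef=f'$ lies in $I(V_P)$. $\square$

\subsection{Charts}
Let $\eta\in\tG(F)$ be semisimple. The decomposition $\fg=\fg_\eta\oplus(1-\ad_\eta)\fg$ embeds $\fg_\eta^*$ in $\fg^*$. For saturated $\Omega$, define an operator $P_\Omega$ on $I(\fg_\eta)$ by
$$(P_\Omega\varphi)^\wedge=\mathbf 1_{\ch^{-1}(\Omega)}\,\hat\varphi.$$

A {\it chart} at $\eta$ consists of a neighbourhood $\fu$ of $0$ in $\fg_\eta$ and an equivariant open embedding $\ex:\fu\to G_\eta(F)$, subject to the following conditions. The set $\fu$ is open, closed, invariant under $Z_G(\eta;F)$ and compact modulo conjugation. The set $V$ of conjugates of $\ex(\fu)\eta$ is open and closed. Finally, descent gives an isomorphism $f\mapsto f_\eta$ from $I(V)$ onto $I(\fu)^{Z_G(\eta;F)}$, characterized by
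$$I^{\tG}(\ex(X)\eta,\omega,f)=I^{G_\eta}(X,\omega,f_\eta).$$
Small $\fu$ with $\ex=\exp$ give charts ([W] 4.1). For any $f\in I(\tG)$, put $f_\eta=(\mathbf 1_Vf)_\eta$. Let $\Av$ be the projection onto the $Z_G(\eta;F)$-invariants. It commutes with $P_\Omega$. The Weyl integration formula gives:

(1) if the measure $f(\gamma)d\gamma$ is an average of conjugates, by elements of $\ker\omega$, of the image of $\varphi(X)dX$ under $X\mapsto\ex(X)\eta$, then $f_\eta$ is a positive multiple of $\Av(\varphi)$.

The local assertion that we need is
$$(L)\qquad (e_\Omega f)_\eta=P_\Omega(f_\eta)\quad\text{for all }f\in I(\tG)\text{ and all saturated }\Omega.$$

\subsection{Descent of the transfer}
Average a projection $X_*(\mathbf T'_1)\to X_*(C_1)$ over the group $\mathbf W$ of $G'_1$ and clear denominators. This gives an isogeny $G'_1\to C_1\times G'$, of degree prime to $p$ in the tame situation. We use it to write $\fg'_1=\mathfrak c_1\oplus\fg'$.

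Let $\epsilon\in\tG'(F)$ be semisimple and elliptic, with $G'_\epsilon$ quasi-split, and let $\epsilon_1\in\tG'_1(F)$ lift it. For a function $f'$ on $\tG'_1(F)$ and a chart, let $f'^{st}_{\epsilon_1}\in SI(\fg'_{1,\epsilon_1})$ be the element supported in the chart whose stable orbital integral at $Y$ is that of $f'$ at $\ex(Y)\epsilon_1$. For small, mutually corresponding exponential charts, that at $\epsilon_1$ being a product $\fu_C\times\fu'$, we have
$$(D)\qquad (\tr f)^{st}_{\epsilon_1}=\mathbf 1_{\fu_C}\otimes\sum_i\tau_i(f_{\eta_i}).$$
This is [W] 4.12(9), which comes from [W1] 3.11. The $\eta_i$ are finitely many stably conjugate elliptic elements corresponding to $\epsilon$. The sum is empty if no element of $\tG(F)$ corresponds to $\epsilon$. The map $\tau_i:I(\fg_{\eta_i})\to SI(\fg'_\epsilon)$ is a constant multiple of the composite of an identification of centres, an ordinary Lie algebra transfer and a non-standard transfer.

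Each of these three maps commutes with the Fourier transform up to a constant ([W] 4.10). Together they relate orbital integrals only at classes which match under $d\xi:\ft^\theta\to\ft'$. The transpose of $d\xi$ is the inclusion $\fa'\subset\fa$. Therefore
$$(1)\qquad \tau_iP_\Omega=P_{\Omega\cap\fa'}\,\tau_i.$$
Moreover $\tau_i$ commutes with the dilation of orbital integrals by a square of $F^\times$, since Lie algebra transfer factors are invariant under such dilations.

For a quasi-split space with inner torsion and its principal datum, $(D)$ reduces to the formula in the proof of [W] Lemma 4.8:
$$(D')\qquad f^{st}_\epsilon=\sum_j\tau'_j(f_{\epsilon_j}).$$
Here the $\epsilon_j$ are stably conjugate to $\epsilon$, and the $\tau'_j$ are transfers between inner forms. They satisfy (1) as well.

\subsection{The induction}
We prove Theorem 1.5 by induction on $\dim G_{AD}$, first (i) and then (ii). Both parts are equalities of stable orbital integrals.

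At non-elliptic points these equalities follow from the induction hypothesis and 1.2(1). For (ii), recall from [W] 4.11 that the constant term of $\tr f$ along a proper Levi subgroup of $G'$ is zero if that Levi is not relevant. Otherwise it is the transfer of $f_{\tM,\omega}$ for an elliptic datum of a proper Levi space $\tM$. Up to conjugacy only finitely many Levi subgroups occur, so in case (A) one $R_0$ serves for all of them.

Consider now the elliptic points. For (i), suppose that $(D')$ holds at $\epsilon$ and that $(L)$ holds at the $\epsilon_j$. By 2.3(1),
$$(1)\qquad (e_\Omega f)^{st}_\epsilon=P_\Omega f^{st}_\epsilon.$$
If $f$ has zero image in $SI$, the stable orbital integrals of $e_\Omega f$ thus vanish on the chart.

For (ii), suppose that (1) holds for $\tG'_1$ at $\epsilon_1$, that $(D)$ holds, that $(L)$ holds at the $\eta_i$, and that

(2) $z+a\sim a$ for all $a\in\fa'$ and all $z$ in the support of $\hat{\mathbf 1}_{\fu_C}$.

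\noindent Then
$$(e_{\Omega'}\tr f)^{st}_{\epsilon_1}=P_{\Omega'}\Big(\mathbf 1_{\fu_C}\otimes\sum_i\tau_if_{\eta_i}\Big)=\mathbf 1_{\fu_C}\otimes\sum_i\tau_iP_\Omega f_{\eta_i}=(\tr e_\Omega f)^{st}_{\epsilon_1}.$$
It remains to construct $\Omega(\pi)$ and to cover the elliptic stable classes by charts with these properties.

\section{Arbitrary residual characteristic}

\subsection{Linearization}
Let $H$ be a connected reductive group over $F$. For $X\in\fh$ and a lattice $\Lambda$ in a subspace of $\fh$, let $[X+\Lambda]$ be the Haar probability measure on $X+\Lambda$. Two measures are {\it equivalent}, written $\equiv$, if they agree on the Borel sets invariant under $H_{SC}(F)$. For $H=G_\eta$, the character $\omega$ is trivial on the image of $H_{SC}(F)$, so equivalent test functions have the same image in $I(\fh)$. We use the same notions on $\fh^*$, which an invariant form identifies with $\fh$.

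Hensel's lemma will be used in the following form. Let $\Phi_0:D\to\Lambda$ be a linear isomorphism of lattices. Suppose $\Phi-\Phi_0$ is a convergent power series on $D$ with coefficients in $\varpi\Lambda$. Then $\Phi$ is a bijection $D\to\Lambda$ preserving Haar probability measures.

\stmt{Lemma}{Let $Z\in\fh$, and let $\mathfrak b\subset[\fh,\fh]$ and $\mathfrak e\subset\fh$ be subspaces such that $\Phi_0(Y,U)=[Y,Z]+U$ is an isomorphism $\mathfrak b\oplus\mathfrak e\to\fh$. Let $pr$ be the projection onto $\mathfrak e$ along $[\mathfrak b,Z]$, and let $\Lambda$ be a lattice of $\fh$. If $t\in F^\times$ is large enough and $X/t$ is close enough to $Z$, then $[X+\Lambda]\equiv[X+pr\Lambda]$.}

Proof. Put $D=\Phi_0^{-1}(\Lambda)$ and $\Phi(Y,U)=\Ad(\exp(Y/t))(X+U)-X$. The coefficients of $\Phi-\Phi_0$ on $D$ tend uniformly to $0$ as $|t|\to\infty$ and $X/t\to Z$. So $[X+\Lambda]$ is the image of the Haar measure of $D$ under $X+\Phi$. This is equivalent to its image under $(Y,U)\mapsto X+U$. $\square$

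\subsection{A uniform form of Howe's lemma}
\stmt{Lemma}{Let $\Lambda$ be a lattice of $\fh$. There are finitely many Cartan subalgebras $\fs_i$ and two lattices $\Lambda'\subset K$ with the following property. For every $X\in\fh$, the measure $[X+\Lambda]$ is equivalent to a finite convex combination of measures $[X'+\Lambda']$ with $X'\in\bigcup_i(\fs_i+K)$.}

Proof. We may shrink $\Lambda$. In the conclusion we may shrink $\Lambda'$ and enlarge $K$. We argue by induction on $\dim[\fh,\fh]$. The centre splits off, so assume $H$ semisimple. Take for $\Lambda$ a multiple of the Lie algebra of a parahoric group scheme. By the Iwasawa decomposition, every parabolic subgroup is then defined by a cocharacter $\mu$ such that $\Lambda$ is the sum of its intersections with the weight spaces of $\mu$.

Let $Z\in\Lambda-\varpi\Lambda$. We study $[X+\Lambda]$ for $|t|$ large and $X/t$ close to $Z$.

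Suppose $Z$ nilpotent. The nilradical $\fn$ of its Jacobson--Morozov parabolic satisfies $Z\in\fn\subset[\fh,Z]$. Choose $\mu$ as above, with values in $H_{SC}$, and put $g=\mu(\varpi)$. Then $\Ad(g)Z\in\varpi\Lambda$, and $\Lambda_1=\Lambda+\Ad(g)^{-1}\Lambda$ is contained in $\Lambda+\fn$. So $\Lambda$ and $\Lambda_1$ have the same image in $\fh/[\fh,Z]$. By Lemma 3.1, applied twice,
$$[X+\Lambda]\equiv[X+\Lambda_1]\equiv[\Ad(g)X+\Ad(g)\Lambda_1].$$
Since $\Ad(g)\Lambda_1\supset\Lambda$, the last measure is a convex combination of measures $[X'+\Lambda]$ with $X'\in t\varpi\Lambda$. We have decreased the norm without changing the lattice.

Suppose now that the semisimple part $Z_s$ is not zero. Let $M$ be its centralizer and $\mathfrak r=[\fh,Z_s]$. Conjugating by an element close to $1$, we may assume $X\in\fm$. By Lemma 3.1, $[X+\Lambda]\equiv[X+\Lambda_M]$, where $\Lambda_M$ is the projection of $\Lambda$ to $\fm$. The induction hypothesis for $(M,\Lambda_M)$ gives a convex combination of measures $[X'+\Lambda'_M]$ with $X'\in\fs+K_M$, for $\fs$ in a finite set.

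A coset occurring with positive coefficient meets an $M(F)$-conjugate of $X+\Lambda_M$. Choose $X'$ in that intersection. Then $X'/t$ is $M(F)$-conjugate to an element close to $Z$. So the eigenvalues of $\ad(X'/t)$ are bounded, and its determinant on $\mathfrak r$ has a fixed non-zero absolute value. Now a subset of $\fs+K_M$ with bounded eigenvalues is bounded, because $\fs$ contains no non-zero nilpotent element. Hence $X'/t$ stays in a compact set of elements of $\fm$ acting invertibly on $\mathfrak r$. Lemma 3.1 applies uniformly on this set. For a fixed lattice $\Lambda_{\mathfrak r}$ of $\mathfrak r$ and $|t|$ large, it gives
$$[X'+\Lambda'_M]\equiv[X'+(\Lambda'_M\oplus\Lambda_{\mathfrak r})].$$
This is of the required form.

Finitely many neighbourhoods of the two kinds cover the compact set $\Lambda-\varpi\Lambda$. Starting from any $X$, the first step can be repeated only finitely often. We end either with the second step or in a fixed bounded set, which we include in $K$. $\square$

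\subsection{Lattices adapted to a linear form}
Let $\eta$ be semisimple, $H=G_\eta$ and $\fq=(1-\ad_\eta)\fg$. Let $S$ be a maximal torus of $H$ and $T$ its centralizer in $G$. Let $\cO$ run over the orbits of roots of $T$ under $\Gamma_F$, $\ad_\eta$ and $-1$, together with a symbol $0$. Then $\fg=\bigoplus\fg_\cO$, with $\fg_0=\ft$. In each $\fg_\cO$ fix a lattice $L^0_\cO$ which is the sum of its intersections with $\fh$ and $\fq$. Put $L^0=\bigoplus L^0_\cO$ and $\Lambda_k=\varpi^{-8k}(L^0)^\perp$. Fix also a lattice $K\subset\fh^*$ and an exponential chart at $\eta$.

\stmt{Lemma}{For every large enough integer $k$ there is an $R$ with the following property. For every $\zeta\in\fs^*+\varpi^{-8k}K$, there is a lattice $L\subset\varpi^{8k}L^0$, the sum of its intersections with $\fh$ and $\fq$, such that:

(i) $\exp(L)$ is a group, and $\chi_\zeta(\exp X)=\psi(\la\zeta,X\ra)$ is a character of it;

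(ii) $\ch(\zeta+L^\perp)$ lies in a single $R$-cell;

(iii) $[\zeta+\Lambda_k\cap\fh^*]\equiv[\zeta+L^\perp\cap\fh^*]$;

(iv) let $f_\zeta$ be the function $j\eta\mapsto\chi_\zeta(j)^{-1}$ on $\exp(L)\eta$, and $\varphi_\zeta$ the function $\psi(-\la\zeta,\cdot\ra)$ on $L\cap\fh$, both extended by zero; then $(f_\zeta)_\eta$ is a positive multiple of $\Av(\varphi_\zeta)$.}

Proof. Write $\zeta=\zeta_0+\zeta_1$, with $\zeta_0\in\fs^*\subset\ft^*$ and $\zeta_1\in\varpi^{-8k}K$. Below, $O(1)$ is bounded independently of $k$ and $\zeta$. The number $d_\cO=-v(\la\zeta_0,\check\alpha\ra)$ does not depend on $\alpha\in\cO$. Put $d_0=-\infty$. Call $\cO$ {\it big} if $d_\cO>14k$, and {\it small} otherwise. Define
$$L=\bigoplus\varpi^{m_\cO}L^0_\cO,\qquad m_\cO=\begin{cases}8k&\text{if $\cO$ is small,}\\ \lceil d_\cO/2\rceil+2k&\text{if $\cO$ is big.}\end{cases}$$

The coroot of $\alpha+\beta$ is a rational combination of $\check\alpha$ and $\check\beta$. So, if $[\fg_\cO,\fg_{\cO'}]$ has a component in $\fg_{\cO''}$, then $d_{\cO''}\leq\max(d_\cO,d_{\cO'})+O(1)$. This gives $m_{\cO''}\leq\max(m_\cO,m_{\cO'})+k+O(1)$. Also $2m_\cO-d_\cO\geq2k$ for every $\cO$. Writing $[L,L]$ for the $\mathfrak o$-span of the brackets, we obtain
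$$(1)\qquad [L,L]\subset\varpi^{7k-O(1)}L,\qquad \la\zeta,[L,L]\ra\subset\varpi^{2k-O(1)}\mathfrak o.$$
Part (i) follows from the Campbell--Hausdorff formula.

Let $D$ be the lattice of $Y\in\bigoplus_{\rm big}\fg_\cO$ such that $Y\cdot\zeta_0\in L^\perp$, for the coadjoint action. The map $Y\mapsto Y\cdot\zeta_0$ is a bijection from $D$ onto the big part of $L^\perp$. For big $\cO$ we have $d_\cO-2m_\cO\geq-4k-2$, so $D\subset\varpi^{-4k-O(1)}L$. By (1) and duality,
$$D\cdot L^\perp\subset\varpi^{3k-O(1)}L^\perp.$$
Let $\Lambda^s$ be the small part of $L^\perp$, which is also that of $\Lambda_k$. Let $\zeta'\in\zeta_0+\varpi^{-O(1)}L^\perp$. Hensel's lemma, with $\Phi_0(Y,U)=Y\cdot\zeta_0+U$, shows that

(2) $(Y,U)\mapsto\Ad^*(\exp Y)(\zeta'+U)$ is a bijection from $D\oplus\Lambda^s$ onto $\zeta'+L^\perp$ preserving Haar probability measures.

\noindent If $\zeta'\in\fh^*$, the same holds for the $\eta$-fixed parts. Hence $[\zeta+L^\perp\cap\fh^*]\equiv[\zeta'+\Lambda^s\cap\fh^*]$ for every $\zeta'\in\zeta+\Lambda_k\cap\fh^*$. Averaging over $\zeta'$ gives (iii).

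Since $m_\cO>9k$ for big $\cO$, the big part of $\zeta_1$ lies in $L^\perp$. Apply (2) with $\zeta'$ equal to $\zeta_0$ plus the small part of $\zeta_1$. Every element of $\zeta+L^\perp$ is then conjugate to an element of $\zeta'+\Lambda^s$. Let $M\supset T$ be the subgroup whose roots are those in the rational span of the small roots. The values of $\zeta_0$ on the coroots of $M$ have valuation at least $-14k-O(1)$. So $\zeta'+\Lambda^s\subset z+B$, where $z\in\fm^*$ is $M$-invariant and $B\subset\fm^*$ is a compact set depending only on $k$ and $M$. Now $\ch(z+b)$ is represented by $z+\ch_M(b)$, and there are finitely many possible $M$. This proves (ii).

Put $Q=(1-\ad_\eta)^{-1}(L\cap\fq)$, inside $\fq$. As $\ad_\eta$ preserves each $\fg_\cO$, both $Q$ and $\ad_\eta Q$ lie in $\varpi^{-O(1)}L$. For $Y\in Q$ and $X\in L\cap\fh$, write
$$\exp(Y)\exp(X)\eta\exp(-Y)=\exp(\Psi(Y,X))\eta.$$
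Then $\Psi(Y,X)$ is $X+(1-\ad_\eta)Y$ plus terms in $\varpi^{-O(1)}[L,L]$. By (1), $\Psi$ is a bijection $Q\oplus(L\cap\fh)\to L$ preserving Haar probability measures. Since $\zeta$ vanishes on $\fq$, we also have $\psi(\la\zeta,\Psi(Y,X)\ra)=\psi(\la\zeta,X\ra)$. For $k$ large, $\omega$ is trivial on $\exp(Q)$. So (iv) follows from 2.2(1). $\square$

\medskip
We record two consequences. Every compact set lies in $\Lambda_k$ for large $k$, so (ii) gives:

(3) for every compact $B\subset\fh^*$, there is an $R$ such that each set $\ch(\zeta_0+B)$, $\zeta_0\in\fs^*$, lies in a single $R$-cell.

Next let $\fu_0$ be the given chart. Choose a lattice $L_1\subset\fh$ whose conjugates cover $\fu_0$. Apply Lemma 3.2 to $L_1^\perp\subset\fh^*$. For each of the resulting tori, choose $L^0$ so large that $(L^0)^\perp\cap\fh^*\subset\Lambda'$. The Fourier transform of a function supported in $\varpi^{8k}L_1$ is invariant under $\varpi^{-8k}L_1^\perp$. We dilate the conclusion of Lemma 3.2 by $\varpi^{-8k}$ and use (iii). For $k$ large, we obtain:

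(4) every element of $I(\varpi^{8k}\fu_0)$ is a linear combination of functions $\varphi_\zeta$, attached to finitely many pairs $(S,L^0)$. Each $\varphi_\zeta$ is equivalent to a multiple of $\varphi'_\zeta=\psi(-\la\zeta,\cdot\ra)\mathbf 1_{\varpi^{8k}L^0\cap\fh}$.

\subsection{The infinitesimal character}
Let $\fg_\flat$ be the set of $X\in\fg$ whose eigenvalues in every algebraic representation have valuation $>v(p)$. The exponential converges and is injective on this invariant set. Let $\Omega\subset\fa$ be $W$-invariant. An {\it $\Omega$-pair} is a lattice $L\subset\fg_\flat$ together with $\zeta\in\fg^*$, such that (i) of Lemma 3.3 holds and $\ch(\zeta+L^\perp)\subset\Omega$. A representation {\it contains} the pair if $\chi_\zeta$ occurs in its restriction to $\exp(L)$.

(1) If an irreducible $\pi$ contains an $\Omega_1$-pair and an $\Omega_2$-pair, then $\Omega_1\cap\Omega_2\neq\emptyset$.

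Proof. The two characters intertwine. After conjugating one pair, they agree on $\exp(L_1)\cap\exp(L_2)=\exp(L_1\cap L_2)$. So $\zeta_1-\zeta_2\in L_1^\perp+L_2^\perp$, and the two cosets meet. $\square$

(2) There is an $R_0$ such that every irreducible $\pi$ contains an $\Omega$-pair with $\Omega$ a single $R_0$-cell.

Proof. Use 3.3 with $\tG=G$, $\omega=1$, $\eta=1$ and a fixed large $k$. The character of $\pi$ is positive on the characteristic function of a small enough open subgroup. By 3.3(4), it is therefore non-zero on some $f_\zeta$. So $\pi$ contains $\chi_\zeta$. $\square$

For $R\geq R_0$, let $\Omega(\pi)$ be the unique $R$-cell $\Omega$ such that $\pi$ contains an $\Omega$-pair.

We check 1.3(1). Let $\pi$ be a subquotient of the representation induced from $\sigma$ along $P=MN$, and let $(L,\zeta)$ be an $\Omega(\pi)$-pair contained in $\pi$. By Mackey's formula, after conjugating the pair, the inflation of $\sigma$ contains the restriction of $\chi_\zeta$ to $\exp(L\cap\mathfrak p)$. Thus $\zeta\in(L\cap\fn)^\perp$. Changing $\zeta$ by an element of $L^\perp$, we may assume that it vanishes on $\fn$. Let $L_M$ be the projection of $L\cap\mathfrak p$ to $\fm$. Every element of $\zeta|_\fm+L_M^\perp$ is the restriction of an element of $\zeta+L^\perp$ vanishing on $\fn$, and the two have the same image in $\fa/W$. So $(L_M,\zeta|_\fm)$ is an $\Omega(\pi)$-pair contained in $\sigma$. By (1), $\Omega(\sigma)$ meets $\Omega(\pi)$, hence is contained in it.

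\stmt{Lemma}{For fixed $R\geq R_0$, there is a constant $b$ such that, for every irreducible $\pi$ and every $a\in\Omega(\pi)$,
$$|\mathrm{depth}(\pi)-\max(0,-v(a))|\leq b.$$}

Proof. Here $O(1)$ is independent of $\pi$. The Moy--Prasad filtrations at the points of a closed alcove agree with the filtration $\exp(\varpi^mL^0)$ up to a bounded shift, for $m$ large. Put $d=\max(0,-v(a))$. For the pair found in (2), we have $v(\zeta_0)\geq-d-O(1)$ by 3.3(3). So $L$ contains $\varpi^mL^0$ for some $m=d+O(1)$, and we can take $m$ such that $\chi_\zeta$ is trivial on $\exp(\varpi^mL^0)$. This bounds the depth from above.

Conversely, if $\pi$ has depth $r$, it contains a pair $(\varpi^mL^0,0)$ with $m=r+O(1)$. This is an $\Omega$-pair for $\Omega=\{v\geq-r-O(1)\}$. By (1), $d\leq r+O(1)$. $\square$

\subsection{The local assertion}
\stmt{Proposition}{Let $\eta$ be compact and semisimple. Every small enough exponential chart at $\eta$ satisfies $(L)$ for all large enough $R$.}

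Proof. Take $\fu_0$ and $k$ as in 3.3(4), and a chart $\fu\subset\varpi^{8k}\fu_0$ with associated set $V$. We first show that, for $R$ large,

(1) $e_\Omega$ preserves $I(V)$, and $(L)$ holds for $f\in I(V)$.

Let $\Omega_\zeta$ be the cell of Lemma 3.3(ii). The function $f_\zeta$ is fixed by the idempotent of $\exp(L)$ which projects onto $\chi_\zeta$. Every irreducible representation containing $\chi_\zeta$ has cell $\Omega_\zeta$. So $e_{\Omega_\zeta}f_\zeta=f_\zeta$. On the other hand, $\hat\varphi_\zeta$ is supported in $\zeta+L^\perp$, so $P_{\Omega_\zeta}\varphi_\zeta=\varphi_\zeta$.

By 3.3(4) and Lemma 3.3(iv), any $f\in I(V)$ is a combination of the $f_\zeta$. Hence $e_\Omega f$ is supported in the set associated with $\fu_0$, and its descent to $\fu_0$ is $P_\Omega f_\eta$. It remains to see that $P_\Omega f_\eta\in I(\fu)$. Now $f_\eta=\mathbf 1_\fu f_\eta$ is a combination of the functions $\mathbf 1_\fu\varphi'_\zeta$. The Fourier transform of such a function is supported in $\zeta+B$, with $B$ compact and independent of $\zeta$. By 3.3(3), for $R$ large, $P_\Omega$ either fixes or kills each of these functions. This proves (1).

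Let $G(F)^\natural\supset G(F)^1$ be the common kernel of the $|\chi|$, for $\chi$ a $\theta$-invariant rational character of $G$. The coset $\tG^\natural=G(F)^\natural\eta$ is invariant under conjugation and contains $V$ if $\fu$ is small. The set $V^c=(\tG_c\cap\tG^\natural)-V$ is invariant, open and closed. Its semisimple elements are conjugate into a compact set. Indeed, there are finitely many maximal twisted tori up to conjugacy, and in each of them $\tG_c\cap\tG^\natural$ is compact modulo $(1-\theta)T(F)$.

So $V^c$ is a finite union of sets attached to small charts. By (1), $e_\Omega$ preserves $I(V^c)$ for $R$ large. By Lemma 2.1 and 1.2(2), it preserves $I(\tG(F)-(\tG_c\cap\tG^\natural))$. Therefore it commutes with $\mathbf 1_V$, and (1) implies $(L)$. $\square$

\subsection{Proof of the theorem in case (A)}
Let $(a_1,a)\in Z(G'_1;F)\times A_{\tG}(F)$ have a common image in $G'$. Translation by this pair multiplies $\Delta_1$ by a constant ([KS] 5.1), and central translations commute with the Bernstein centres. So it is enough to check (ii) at elliptic points modulo such translations. Since $\mathbf G'$ is elliptic, these points are conjugate into a compact set of elliptic semisimple elements.

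Every element of this set is stably conjugate to some $\epsilon_1$ as in 2.3. Choose charts there so small that $(D)$, $(D')$ and Proposition 3.5 apply. Finitely many of them cover all the stable classes in question. Choose $R_0$ so large that $(L)$ and 2.4(2) hold for this finite family. Then 2.4 gives (ii). Part (i) is proved in the same way, working modulo $A_{\tG}(F)$. $\square$

\section{The tame case}

\subsection{The cell of a representation}
Assume $(G,\tG,\mathbf a)$ tame. Every maximal torus splits over a Galois extension of degree prime to $p$. On such a torus the norm is onto on pro-$p$ parts, so a character whose parameter is trivial on $P_F$ is trivial on the topologically unipotent elements. In particular, $\omega$ is trivial on the topologically unipotent elements of $G(F)$.

We use the Moy--Prasad filtrations $G_{x,r}$, $\fg_{x,r}$, $\fg^*_{x,r}$, for $x$ in the reduced building, and the following standard facts about tame groups ([AD], [KP]).

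(1) These filtrations (with $r>0$ for the group) are induced by those over any finite extension of $F$. The union of the $G_{x,0+}$ is the set of topologically unipotent elements. The union of the $\fg_{x,0+}$ is the set of topologically nilpotent elements.

(2) The function $x\mapsto\max\{s;\zeta\in\fg^*_{x,s}\}$ is continuous and concave. Its supremum is $v(\ch\zeta)$.

Suppose $x$ and $r$ rational. Over a suitable finite Galois extension $E$, the group $G$ splits, $x$ is hyperspecial and $r\in v(E^\times)$. After scaling, an element $\zeta\in\fg^*_{x,-r}$ has a reduction $\bar\zeta$ in the dual Lie algebra of the reductive special fibre $\bar G$. Over the integers of a further extension, we can conjugate $\zeta$ so that it vanishes on the nilradical of a Borel subalgebra. This shows:

(3) the semisimple part of $\bar\zeta$ determines $\ch(\zeta)$ modulo $\{v>-r\}$, up to $W$.

For $r>0$, an element $\zeta\in\fg^*_{x,-r}$ defines a character $\chi_\zeta$ of $G_{x,r}/G_{x,r+}$. By (2) and (3), this character is non-degenerate if and only if $v(\ch\zeta)=-r$. In that case $\ch(\zeta+\fg^*_{x,(-r)+})$ lies in a single cell for relation (B).

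By [MP1] and [MP2], an irreducible $\pi$ contains such a non-degenerate character if and only if its depth is $r$. Moreover, the cosets of two such characters have conjugates which meet. We define $\Omega(\pi)$ to be their common cell. If $\pi$ has depth zero, we put $\Omega(\pi)=\{v\geq0\}$. Thus
$$(4)\qquad \mathrm{depth}(\pi)=\max(0,-v(a))\quad\text{for }a\in\Omega(\pi).$$
Property 1.3(1) follows from the Mackey argument of 3.4, applied to $G_{x,r}$ or $G_{x,0+}$. One conjugates $x$ into the building of $M$, so that the projected subgroup is $M_{x,r}$ or $M_{x,0+}$.

\subsection{Generators of the compact part}
The set $\tG(F)$ acts on the building by isometries. An element is compact exactly when it fixes a point.

\stmt{Lemma}{The space $I(\tG_c)$ is spanned by the following functions, where $\gamma x=x$:

(a) the characteristic functions of the cosets $G_{x,0+}\gamma$;

(b) the functions $k\gamma\mapsto\chi_\zeta(k)^{-1}$ on $G_{x,r}\gamma$, where $r>0$ and $\chi_\zeta$ is non-degenerate and fixed by $\ad_\gamma$.}

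Proof. Let $\mathcal D$ be a non-zero linear form on $I(\tG_c)$ vanishing on these functions. The functions $\mathbf 1_{G_{x,s+}\gamma}$, for $\gamma x=x$ and $s\geq0$, span $C_c^\infty(\tG_c)$. Let $r$ be the infimum of the $s$ for which $\mathcal D$ is non-zero on one of them.

This infimum is attained. Take a sequence $(x_i,s_i,\gamma_i)$ with $s_i\to r$. After conjugation and extraction, $x_i$ tends to a point $x$. The orbits in the building are discrete. So, for large $i$, both $\gamma_i$ and $G_{x_i,s_i+}$ fix $x$, and $G_{x,r+}\subset G_{x_i,s_i+}$. Thus $\mathcal D$ is non-zero on a coset $G_{x,r+}\gamma$ with $\gamma x=x$.

By (a), $r>0$. Expanding in characters of $G_{x,r}/G_{x,r+}$, we find $\zeta$ such that $\mathcal D(f)\neq0$, where $f(k\gamma)=\chi_\zeta(k)^{-1}$ on $G_{x,r}\gamma$. Conjugation by $k_0\in G_{x,r}$ fixes $\mathcal D$ and multiplies $f$ by $\chi_\zeta(k_0)\chi_\zeta(\ad_\gamma k_0)^{-1}$ or its inverse. So $\ad_\gamma$ fixes $\chi_\zeta$. By (b), $\chi_\zeta$ is degenerate.

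Take a small ball about $x$. For $y$ in this ball we have
$$G_{x,r+}\subset G_{y,r}\subset G_{x,r}\subset G_{y,0+}.$$
The character $\chi_\zeta$ is trivial on $G_{y,r}$ if and only if $\zeta\in\fg^*_{y,(-r)+}$. The set of such $y$ in the ball is stable under $\gamma$. By 4.1(2) it is non-empty, and it contains the closed convex hull of each of its finite subsets. The circumcentre of a $\gamma$-orbit is therefore such a point $y$, fixed by $\gamma$. We have $G_{y,r}=G_{y,s+}$ for some $s<r$. So $f$ is a combination of functions $\mathbf 1_{G_{y,s+}\gamma'}$ with $\gamma'y=y$. This contradicts the definition of $r$. $\square$

\subsection{A substitute for the logarithm}
The lattice $X_*(\mathbf T)\otimes\mathbb Z_p$ has a unimodular $\mathbf W$-invariant symmetric form $B$. To see this, start from any non-degenerate invariant form. As $p\nmid|\mathbf W|$, its Jordan splitting can be chosen $\mathbf W$-stable, and we rescale each block.

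Write $B=\sum c_i\,\mu_i\otimes\mu_i$, with $c_i\in\mathbb Z_p$ and $\mu_i\in|\mathbf W|X^*(\mathbf T)$. Let $h\in\mathbb Z_p[X^*(\mathbf T)]$ be the $\mathbf W$-average of $\frac12\sum c_i(e^{\mu_i}+e^{-\mu_i})$. Then

(1) $h$ is $\mathbf W$-invariant, its differential at $1$ is zero, and its Hessian there is a unimodular form $B$.

\noindent The rest of the construction uses only (1). The function $h$ extends to a class function on $G$, and $B$ to an invariant form on $\fg$. Both are defined over $F$, are invariant under every $\ad_\gamma$, and are integral on every Chevalley model. Since $p$ is odd, each coroot is primitive modulo $p$. So $B(\check\alpha,\check\alpha)$ is a unit, and $B$ is unimodular on these models. Define a morphism $\ell$ from $G$ to its Lie algebra by
$$B(\ell(g),Y)=\frac{d}{dt}h(\exp(tY)g)\Big|_{t=0}.$$
It is equivariant for all $\ad_\gamma$, integral on Chevalley models, and maps each maximal torus into its Lie algebra. We have $\ell(1)=0$.

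Let $D_u$ be the derivative at $1$ of $k\mapsto\ell(ku)$. Then $D_1=1$ and $D_{gug^{-1}}=\Ad(g)D_u\Ad(g)^{-1}$. Let $u$ be topologically unipotent and fix a rational point $x$. With $E$ as in 4.1, its reduction $\bar u\in\bar G$ is unipotent. Let $\bar B$ be a Borel subgroup containing $\bar u$. Conjugation by a strictly dominant cocharacter contracts $\bar u$ to $1$, hence $D_{\bar u}$ to $1$. Therefore

(2) $D_{\bar u}-1$ strictly raises the weights of this cocharacter.

\noindent In particular $D_{\bar u}$ is invertible. Taylor's formula, Hensel's lemma over $E$ and Galois descent now give:

(3) for $r>0$, $\ell$ is a bijection $G_{x,r}u\to\ell(u)+\fg_{x,r}$ preserving Haar probability measures, and $\ell(ku)\equiv\ell(u)+D_u\ell(k)$ modulo $\fg_{x,r+}$ for $k\in G_{x,r}$.

\noindent For $u=1$, this induces the Moy--Prasad isomorphism.

It follows that $\ell$ is a bijection from the topologically unipotent elements onto the topologically nilpotent ones. Only injectivity needs a word. The points $y$ with $X\in\fg_{y,0+}$ form a convex set. On this set the preimage of $X$ in $G_{y,0+}$ is locally constant in $y$, hence constant. We write $\ex$ for the inverse bijection.

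For a root $\alpha$ of a maximal torus $T$, the function $d\alpha\circ\ell$ on the formal group of $T$ vanishes on $\ker\alpha$, by equivariance under the reflection. So it is $\alpha-1$ times an integral power series with constant term $1$. Hence

(4) for topologically nilpotent $X\in\ft$, $\alpha(\ex X)-1$ is $d\alpha(X)$ times a principal unit.

Assume now that the whole situation is tame. The kernel of the isogeny $\mathbf T^{\theta,0}\to\mathbf T'$ is killed by $|\mathbf W|$. So the restriction of $h$ to $\mathbf T^{\theta,0}$ comes from a function $h'$ on $\mathbf T'$. This function satisfies (1) for $G'$, because the $\theta$-fixed part of $X_*(\mathbf T)\otimes\mathbb Z_p$ is an orthogonal summand. On $G'_1$ we use the pull-back of $h_C+h'$ under the isogeny of 2.3, where $h_C$ satisfies (1) for $C_1$. With these choices,

(5) $\xi(\ex X)=\ex(d\xi(X))$ for topologically nilpotent $X\in\ft^\theta$, and the maps $\ex$ commute with the projection $G'_1\to G'$.

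\subsection{Large charts}
Call $\eta\in\tG(F)$ a {\it $p'$-element} if $\ad_\eta$ has finite order prime to $p$.

(1) Every compact $\gamma$ can be written $u\eta$, with $\eta$ a $p'$-element and $u\in G_\eta(F)$ topologically unipotent. In any such decomposition, $\ad_\eta$ is a limit of powers of $\ad_\gamma$.

Proof. Take the topological Jordan decomposition of $\ad_\gamma$. Its pro-$p$ part is inner, since $\theta$ has order prime to $p$. It lifts uniquely to a topologically unipotent element of $G_{SC}(F)$, since $p\nmid|Z(G_{SC})|$. Let $u$ be the image of this lift. By uniqueness, $u$ commutes with $\gamma$. Put $\eta=u^{-1}\gamma$. Then $u\in G_\eta(F)$, because $Z_G(\eta)/G_\eta$ has order prime to $p$. The last assertion is the uniqueness of the decomposition of $\ad_\gamma$. $\square$

(2) If $u\eta=u'\eta'$ are two such decompositions, then $\eta'=z\eta$ with $z$ central and topologically unipotent. If $\eta$ and $\eta'$ are conjugate over $\bar F$, then $z=1$.

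Proof. We have $\ad_\eta=\ad_{\eta'}$, which gives the first assertion, with $z=u'^{-1}u$ fixed by $\ad_\eta$. If $\eta'=g\eta g^{-1}$, then $\ad_\eta(g)=z^{-1}g$. Iterating, we see that the order of $\ad_\eta$ kills $z$. So $z=1$. $\square$

For a $p'$-element $\eta$, let $\fu_\eta$ be the set of topologically nilpotent elements of $\fg_\eta$. The map $(g,X)\mapsto g\ex(X)\eta g^{-1}$ on $G(F)\times\fu_\eta$ is submersive, since the eigenvalues of $1-\ad_{\ex(X)\eta}$ on $\fg/\fg_\eta$ are units. By (2), its fibres are the orbits of $Z_G(\eta;F)$. By (1) and (2), the distinct images of these maps partition $\tG_c$, so they are open and closed. The Weyl discriminants agree by 4.3(4). Thus $(\fu_\eta,\ex)$ is a chart.

\subsection{The local assertion}
\stmt{Proposition}{The chart $(\fu_\eta,\ex)$ satisfies $(L)$ for relation (B).}

Proof. By Lemma 2.1, it is enough to treat a generator $f$ from Lemma 4.2. Let $J\gamma$ be its support. Let $\Omega_f$ be $\{v\geq0\}$ in case (a), and the cell of $\ch(\zeta)$ in case (b). By 4.1, $e_{\Omega_f}f=f$. So we must prove that $P_{\Omega_f}f_\eta=f_\eta$.

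We may assume that $J\gamma$ meets the set attached to the chart. After conjugation, we may then assume $\gamma=u\eta$ with $u\in\ex(\fu_\eta)$. By 4.4(1), both $u$ and $\eta$ fix $x$ and, in case (b), $\chi_\zeta$. The number $r$ is rational. We may take $x$ rational without changing $f$, as the conditions on $x$ are given by rational affine equalities and inequalities.

Each graded piece of the Moy--Prasad filtration of $J$ is the sum of its $\eta$-fixed part and a complement on which $1-\ad_\gamma$ is invertible. By successive approximation, Haar measure on $J\gamma$ is the average of the $J$-conjugates of Haar measure on $J^\eta\gamma$. The function $f$ is invariant under conjugation by $J$. By 2.2(1) and 4.3(3), $f_\eta$ is therefore a multiple of $\Av(\varphi)$, where $\varphi(X)=f(\ex(X)\eta)$.

In case (a), $\varphi$ is the characteristic function of $\ell(u)+\fg_{x,0+}^\eta$. So $\hat\varphi$ is supported in $\fg^*_{x,0}$, and we are done.

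In case (b), average $\zeta$ over $\ad_\eta$, so that $\zeta\in\fg_\eta^*$. Put $\zeta'=\zeta\circ D_u^{-1}$, which also lies in $\fg_\eta^*\cap\fg^*_{x,-r}$. By 4.3(3), $\varphi$ is a multiple of $\psi(-\la\zeta',\cdot\ra)$ on $\ell(u)+\fg^\eta_{x,r}$, and is zero elsewhere. So $\hat\varphi$ is supported in $\zeta'+\fg^*_{x,(-r)+}$. By 4.1(3), it remains to show that $\bar\zeta$ and $\bar\zeta'$ have conjugate semisimple parts.

Identify $\bar\zeta$ with an element of $\mathrm{Lie}(\bar G)$ by means of $B$. The unipotent element $\bar u$ centralizes both of its Jordan components. The centralizer of the semisimple part has a reductive identity component $\bar M$ of maximal rank. Its component group is a subquotient of $W$, so $\bar u\in\bar M$. By Kempf's theorem [Ke], the centralizer in $\bar M$ of the nilpotent part lies in a parabolic subgroup of $\bar M$ whose nilradical contains this nilpotent part. Choose a Borel subgroup of this parabolic containing $\bar u$, and extend it to a Borel subgroup $\bar B$ of $\bar G$.

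Then $\bar u\in\bar B$, and the linear form $\bar\zeta$ vanishes on the nilradical of $\mathrm{Lie}(\bar B)$. By 4.3(2), $\bar\zeta'$ and $\bar\zeta$ agree on $\mathrm{Lie}(\bar B)$. So they have conjugate semisimple parts. $\square$

\subsection{Descent of the transfer on large charts}
\stmt{Proposition}{Assume the situation tame. Let $\epsilon\in\tG'(F)$ be an elliptic $p'$-element with $G'_\epsilon$ quasi-split. After multiplying $\epsilon$ by a topologically unipotent element of $Z(G';F)$, the $\eta_i$ are $p'$-elements and $(D)$ holds for the charts of 4.4.}

Proof. Suppose that no strongly $\tG$-regular element of $\ex(\fu_\epsilon)\epsilon$ corresponds to an element of $\tG(F)$. Then every transfer vanishes on the chart, and $(D)$ holds with the empty sum. Otherwise, take a diagram $(\delta_0,B',T',B,T,\gamma_0)$ with $\delta_0\in\ex(\fu_\epsilon)\epsilon$.

Write $\gamma_0=\nu e$ as in [W] 2.2. Let $n_\alpha$ be the length of the $\theta$-orbit of a root $\alpha$, and $N\alpha$ the sum of this orbit. Then $\ad_{\gamma_0}^{n_\alpha}$ acts on the root line by $\pm N\alpha(\nu)$. The roots of $G'$ are of the form $N\alpha$ or $2N\alpha$ ([W] 1.6). The valuations of the eigenvalues of $\ad_{\gamma_0}$ are the numbers $\la\alpha,\mu\ra$, for a rational cocharacter $\mu$ of $T$ fixed by $\theta$ and $\Gamma_F$. Since $\delta_0$ is compact, $\xi(\mu)$ is central in $G'$. Since $\mathbf G'$ is elliptic, $\mu$ is central in $G$. So $\gamma_0$ is compact.

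Write $\gamma_0=u_0\eta$ as in 4.4(1), with $u_0\in T^{\theta,0}(F)$. Then $\xi(u_0)^{-1}\delta_0$ is a $p'$-element, joined to $\eta$ by a diagram. By 4.4(2), it differs from $\epsilon$ by a central topologically unipotent element. We replace $\epsilon$ by it. All elements of $\tG(F)$ corresponding to $\epsilon$ are stably conjugate to $\eta$ ([W] 4.9(1)), so they are $p'$-elements.

Let $a$ be a large even power of $p$. Let $Y\in\fu_\epsilon$ be such that $\ex(Y)\epsilon$ is strongly $\tG$-regular. Consider the pairs $(\eta',X)$ for which there is a diagram $(\epsilon,B',T',B,T,\eta')$ with $Y\in\ft'$, $X\in\ft^\theta$ and $d\xi(X)=Y$. We claim:

(1) the maps $(\eta',X)\mapsto\ex(X)\eta'$ and $(\eta',X)\mapsto\exp(aX)\eta'$ identify the $G(F)$-classes of such pairs with the classes corresponding to $\ex(Y)\epsilon$ and to $\exp(aY)\epsilon$ respectively. The two images of a pair have the same centralizer.

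\noindent For surjectivity, take a diagram joining $\ex(Y)\epsilon$ to some $\gamma$. Define $X$ by $d\xi(X)=Y$, put $\eta'=\ex(X)^{-1}\gamma$, and use 4.3(5). The argument for $\exp$ is the same. Injectivity follows from 4.4(2), which also shows that both centralizers equal the centralizer of $X$ in $Z_G(\eta')$.

Let $Y_1=(Y_C,Y)$, with $Y_C\in\mathfrak c_1$ topologically nilpotent. We claim next that
$$(2)\qquad \Delta_1(\ex(Y_1)\epsilon_1,\ex(X)\eta')=\Delta_1(\exp(aY_1)\epsilon_1,\exp(aX)\eta').$$
We compute the quotient of the two sides by [W] 2.2, using the same tori for both. Since $p$ is odd, we can take $\chi$-data trivial on principal units.

As in the proof of [W] Lemma 2.8, the factor $\boldsymbol\Delta_{imp}$ is a value of the character of $(T'_1\times_{T'}T)(F)$ defined by the cocycle $\hat V_{\mathfrak T_1}$. This value is taken at a topologically unipotent element. The cocycle is built from the $\chi$-data, from Weyl group elements describing the Galois actions, from a section of $\mathcal G'$ and from $\hat\xi_1$. All of these are trivial on $P_F$. By 4.1, $\boldsymbol\Delta_{imp}=1$.

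The factor $\Delta_{II}$ is a product of values of the $\chi_\alpha$ at constant multiples of $N\alpha(\nu)-1$, $N\alpha(\nu)^2-1$ or $N\alpha(\nu)+1$. For the element $u\eta'$, we have $N\alpha(\nu)=\alpha(u)^{n_\alpha}z_\alpha$, where $z_\alpha$ is a root of unity of order prime to $p$ depending only on $\eta'$. Up to a principal unit, each argument is therefore either a constant, or a constant times $\alpha(u)-1$. By 4.3(4), the arguments on the two sides of (2) differ by a principal unit and a factor $1$ or $a$. As $a$ is a square in $F^\times$, $\chi_\alpha(a)=1$. This proves (2).

Now let $f\in I(\tG)$. By descent on small charts, there is an $f^\flat$ whose orbital integral at $\exp(aX)\eta_i$ equals that of $f$ at $\ex(X)\eta_i$, for all $i$ and all regular $X\in\fu_{\eta_i}$. By (1), (2) and the definition of transfer ([W] 2.4),
$$S^{\tG'_1}(\ex(Y_1)\epsilon_1,\tr f)=S^{\tG'_1}(\exp(aY_1)\epsilon_1,\tr f^\flat).$$
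For $a$ small enough in absolute value, the right side is given by $(D)$ on small charts. The $\tau_i$ commute with dilation by $a$. So the right side is the stable orbital integral of $\sum\tau_i(f_{\eta_i})$ at $Y$. $\square$

\medskip
The same argument, with transfer factor $1$, gives $(D')$ on the charts of 4.4. No central modification is needed there.

\subsection{Proof of the theorem in case (B)}
An elliptic regular element of $\tG'(F)$ is compact. By 4.4(1), it is stably conjugate to an element of $\ex(\fu_\epsilon)\epsilon$, where $\epsilon$ is an elliptic $p'$-element with $G'_\epsilon$ quasi-split. This set is unchanged by the modification of $\epsilon$ in 4.6. On these charts, $(D)$ and $(D')$ hold by 4.6, and $(L)$ holds by 4.5. The Fourier transform of $\mathbf 1_{\fu_C}$ is supported in $\{v\geq0\}$, which gives 2.4(2). So 2.4 applies and proves (ii). Part (i) follows in the same way from $(D')$. $\square$

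\section{Depth and the image of the transfer}

\subsection{Proof of Corollary 1.5}
In the tame situation, the set $\Omega=\{v\geq-r\}$ is saturated, and $e_\Omega=E_r$ by 4.1(4). Similarly $E'_r$ is one of our idempotents, so it descends to $SI$. The set $\Omega'$ lies in $\{v\geq-r\}$, and $(\fa-\Omega)'$ lies in $\{v<-r\}$. By the theorem, $E'_r$ fixes $\tr(E_rf)$ and kills $\tr(f-E_rf)$. This is $(*)$.

In general, fix $R\geq R_0$. Let $b$ be a constant for which Lemma 3.4 holds for both $G$ and $G'_1$, and put $c=R+2b$. If $E_rf=f$, then $e_\Omega f=f$ for the saturated set $\Omega=\{v\geq-r-R-b\}$. The representations with cell in $\Omega'$ have depth at most $r+c$. If $E_{r+c}f=0$, then $e_\Omega f=f$ for $\Omega=\{v<-r-R-b\}$. The representations with cell in $\Omega'$ then have depth greater than $r$. In both cases, apply $e_{\Omega'}$ to any transfer of $f$. $\square$

\subsection{Image, level and characters}
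Choose auxiliary data for each of the finitely many classes of elliptic relevant data $\mathbf G'$. By [W] Proposition 4.11, the total transfer is injective on $I(\tG)$, and its image is the explicit space $I^{\mathcal E}(\tG(F),\omega)$.

\stmt{Proposition}{(i) Assume (A) with $R$ large, or (B) for every datum. The total transfer maps $e_\Omega I(\tG)$ isomorphically onto the space of families in $I^{\mathcal E}(\tG(F),\omega)$ each of whose components is fixed by the corresponding $e_{\Omega'}$. In case (B), the same holds for $E_r$ and the $E'_r$.

(ii) Let $f\in C_c^\infty(\tG(F))$ be left invariant under some $G_{x,r+}$. Then $f$ has a transfer which is a finite sum of functions bi-invariant under groups $(G'_1)_{y,(r+c)+}$. Here $c$ is independent of $f$, $x$ and $r$, and $c=0$ in the tame situation.

(iii) Let $\sum n_j\Theta_{\pi'_j}$ be a stable finite combination of characters on $\tG'_1(F)$, with each $\pi'_j$ irreducible and $C_1(F)$ acting by $\lambda_1$. Suppose that its transfer is $\sum m_i\Theta_{\tilde\pi_i}$, with each $\pi_i$ irreducible. Under (A) or (B), the partial sum over the $j$ with $\Omega(\pi'_j)\subset\Omega'$ is stable. Its transfer is the partial sum over the $i$ with $\Omega(\pi_i)\subset\Omega$. In the tame situation, the identity thus splits according to depth.}

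Proof. For (i), let $f$ be the preimage of such a family. By the theorem, all transfers of $f-e_\Omega f$ vanish, so $f=e_\Omega f$. The converse is immediate, and the argument for $E_r$ is the same.

For (ii), we have $E_rf=f$. So $f$ has a transfer $f'$ fixed by $E'_{r+c}$. The image of this projector is generated, as a left module, by its vectors fixed under the groups $(G'_1)_{y,(r+c)+}$. Thus $f'=\sum a_i*e_i*b_i$, where the $e_i$ are the idempotents of such groups, $a_i\in C_c^\infty(G'_1(F))$ and $b_i\in C^\infty_{c,\lambda_1}(\tG'_1(F))$. The function $\sum e_i*b_i*a_i*e_i$ has the same orbital integrals as $f'$.

Part (iii) is the transpose of the theorem and of $(*)$. $\square$

\subsection{Counterexamples without tameness}
Let $p$ be any prime, and let $E/F$ be cyclic and totally ramified of degree $p$. Take $G=\mathrm{Res}_{E/F}\mathbb G_m$ and $\tG=G\theta$, where $\theta$ generates the Galois group. Take $\mathbf a=1$, $G'=\mathbb G_m$ and $\Delta_1=1$. The transfer is integration along the fibres of the norm. Let $f$ be the characteristic function of $(1+\mathfrak p_E)\theta$, so that $E_0f=f$. Its transfer has support $N_{E/F}(1+\mathfrak p_E)$. By local class field theory, this is a proper subgroup of $1+\mathfrak p_F$. So $E'_0\tr(f)\neq\tr(f)$, and $(*)$ fails. Twisting $\hat\xi_1$ by a character does not change the support, so it does not help.

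The identity also fails for ordinary endoscopy of a split group. Let $F=\mathbb Q_2$ and $G=SL(2)$. Let $G'$ be the norm one torus of a ramified quadratic extension, with quadratic character $\kappa$. In the normalization of [LL], the trivial character of $G'(F)$ transfers to the difference of the two constituents of the representation induced from $\kappa$. These have positive depth, because $\kappa$ is non-trivial on $1+2\mathbb Z_2$.

Thus the constant $c$ of Corollary 1.5 cannot be taken to be $0$ in general.

\bigskip
\noindent{\bf Bibliography}
\medskip

[AD] J. Adler, S. DeBacker: {\it Some applications of Bruhat--Tits theory to harmonic analysis on the Lie algebra of a reductive $p$-adic group}, Michigan Math. J. 50 (2002)

[BC] S. Bhattacharya, T.-H. Chen: {\it A description of the depth-$r$ Bernstein center for rational depths}, arXiv:2510.07845

[BKV] R. Bezrukavnikov, D. Kazhdan, Y. Varshavsky: {\it On the depth $r$ Bernstein projector}, arXiv:1504.01353

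[BL] S. Bhattacharya, S. Li: {\it Stability of certain elements in the Bernstein center}, arXiv:2610.33327

[CDT] T.-H. Chen, S. DeBacker, C.-C. Tsai: {\it Langlands parameters for Moy--Prasad types}, arXiv:2509.07780

[Cl] L. Clozel: {\it Characters of non-connected, reductive $p$-adic groups}, Canad. J. Math. 39 (1987)

[D] J.-F. Dat: {\it Quelques propri\'et\'es des idempotents centraux des groupes $p$-adiques}, J. reine angew. Math. 554 (2003)

[DB] S. DeBacker: {\it Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. ENS 35 (2002)

[GV] R. Ganapathy, S. Varma: {\it On the local Langlands correspondence for split classical groups over local function fields}, J. Inst. Math. Jussieu 16 (2017)

[Ha] T. Haines: {\it The stable Bernstein center and test functions for Shimura varieties}, in {\it Automorphic forms and Galois representations}, vol. 2, Cambridge 2014

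[HC] Harish-Chandra: {\it Admissible invariant distributions on reductive $p$-adic groups}, AMS University Lecture Series 16 (1999)

[HL] G. Henniart, B. Lemaire: {\it La transform\'ee de Fourier pour les espaces tordus sur un groupe r\'eductif $p$-adique}, Ast\'erisque 386 (2017)

[Hn] D. Hansen: {\it Excursion operators and the stable Bernstein center}, preprint 2026

[Ho] R. Howe: {\it The Fourier transform and germs of characters}, Math. Ann. 208 (1974)

[Ke] G. Kempf: {\it Instability in invariant theory}, Ann. of Math. 108 (1978)

[KP] T. Kaletha, G. Prasad: {\it Bruhat--Tits theory: a new approach}, Cambridge 2023

[KS] R. Kottwitz, D. Shelstad: {\it Foundations of twisted endoscopy}, Ast\'erisque 255 (1999)

[KV] D. Kazhdan, Y. Varshavsky: {\it Endoscopic decomposition of certain depth zero representations}, in {\it Studies in Lie theory}, Progress in Math. 243 (2006)

[L] B. Lemaire: {\it Caract\`eres tordus des repr\'esentations admissibles}, arXiv:1007.3576

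[LL] J.-P. Labesse, R. P. Langlands: {\it $L$-indistinguishability for $SL(2)$}, Canad. J. Math. 31 (1979)

[MP1] A. Moy, G. Prasad: {\it Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994)

[MP2] A. Moy, G. Prasad: {\it Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996)

[O] M. Oi: {\it Depth preserving property of the local Langlands correspondence for quasi-split classical groups in a large residual characteristic}, arXiv:1804.10901

[W] J.-L. Waldspurger: {\it Stabilisation de la formule des traces tordue I: endoscopie tordue sur un corps local}, arXiv, January 2014

[W1] J.-L. Waldspurger: {\it L'endoscopie tordue n'est pas si tordue}, Memoirs AMS 908 (2008)

[W2] J.-L. Waldspurger: {\it Repr\'esentations et quasi-caract\`eres de niveau 0; endoscopie}, J. \'Ecole polytechnique 8 (2021), p. 193--278

[Y] J.-K. Yu: {\it Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001)

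\end{document}
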